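# Subregular W-algebras of $\mathfrak{sl}_n$ at admissible levels and quantum $\mathfrak{sl}_{n|1}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Creutzig and Lentner identified the category of weight modules of $L_k(\mathfrak{sl}_2)$ at admissible level with a category of Yetter–Drinfeld modules over a Nichols algebra. We prove the corresponding theorem for the simple subregular W-algebra of $\mathfrak{sl}_n$, for every $n\ge2$ and every nondegenerate admissible level. Their theorem is the case $n=2$. The existence and rigidity of the tensor structure are part of our result. The method also proves the $C_2$-cofiniteness conjecture of Auger, Creutzig and Ridout, and its analogue for all $n$.

## 1. Introduction

### Notation

Fix $n\ge2$ and coprime integers $u,v\ge n$. Put
$$t=u/v,\qquad k=-n+t,\qquad \kappa=\tfrac{n-1}{n}\,t-1 .$$
Let $V=\mathcal W_k(\mathfrak{sl}_n,f_{\rm sub})$ and $W=\mathcal W_k(\mathfrak{sl}_n)$ be the simple subregular and principal W-algebras. For $n=2$ we have $V=L_k(\mathfrak{sl}_2)$. For $n=3$, $V$ is the Bershadsky–Polyakov algebra.

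The algebra $V$ contains a Heisenberg field $J$ of level $\kappa$. Write $N^\lambda$ for the $J_0$-eigenspace of *charge* $\lambda$ in a module $N$. A *weight module* is a module with $J_0$ semisimple and $L_0$ locally finite, such that each $N^\lambda$ has finite-dimensional generalized $L_0$-eigenspaces and conformal weights bounded below. Let $\mathcal D$ be the category of finitely generated weight $V$-modules.

The algebra $W$ is strongly rational [Ar]. Its simple modules $L(\nu,\mu)$ are labelled by dominant weights $\nu,\mu$ of levels at most $u-n$ and $v-n$. Put $L(\mu)=L(0,\mu)$. The fundamental weights are $\varpi_i$, with $\varpi_0=\varpi_n=0$.

On $\mathbb Cc\oplus\mathbb CJ$ take the form $(c,c)=0$, $(c,J)=1$, $(J,J)=\kappa$, and put $a=J-\kappa c$. Writing $\pi_\xi$ for Fock modules, set
$$\Pi_p(\lambda)=\bigoplus_{j\in\mathbb Z}\pi_{pa+(\lambda+j)c},\qquad p\in\mathbb Z,\ \lambda\in\mathbb C/\mathbb Z .$$
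Then $\Pi=\Pi_0(0)$ is the half-lattice vertex algebra. Put $A=W\otimes\Pi$. For a simple $W$-module $L$, we call $L\otimes\Pi_p(\lambda)$ a *standard module of order $p$*. Finite direct sums of standard modules form a semisimple rigid braided category $(\mathcal C,\odot)$. It is the Deligne product of $\operatorname{Rep}W$ with a pointed category, and it is graded by order. Finally, put
$$M=L(\varpi_1)\otimes\Pi_1(0)\quad(v>n),\qquad M=W\otimes\Pi_n(0)\quad(v=n),$$
and let $\mathfrak B(M)$ be the Nichols algebra of $M$ in $\mathcal C$.

### Previous results

For $n=2$, the abelian category $\mathcal D$ was determined in [ACK], its tensor structure was constructed in [C2], and rigidity was proved in [CMY2, NORW]. Using these results and Adamović's embedding $V\subset A$ [Ad], Creutzig and Lentner [CL] proved that $\mathcal D\simeq{}^{\mathfrak B(M)}_{\mathfrak B(M)}\mathcal{YD}(\mathcal C)$.

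For $n\ge3$, the embedding $V\subset A$ is due to [AKR] for $n=3$ and to Fehily [F] in general. For $n=3$, relaxed highest-weight modules were classified in [FKR], and fusion rules were predicted in [FR]. At the special levels where $V$ is a $\mathcal B_p$-algebra, the category can be approached through the singlet algebra [ACKR, CLR]. To my knowledge, even the existence of a tensor structure on $\mathcal D$ was open for general $n\ge3$ and $k$.

### New results

**Theorem A.** *Let $n\ge2$ and let $u,v\ge n$ be coprime.*

1. *Every object of $\mathcal D$ has finite length. Taking socles gives a bijection from standard modules to simple objects of $\mathcal D$.*
2. *$\mathcal D$ is a rigid braided tensor category under the Huang–Lepowsky–Zhang product $\boxtimes$.*
3. *There is an equivalence of braided tensor categories*
$$\mathcal D\ \simeq\ {}^{\mathfrak B(M)}_{\mathfrak B(M)}\mathcal{YD}(\mathcal C).$$
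4. *If $v>n$, then $\mathfrak B(M)\cong\bigoplus_{i=0}^nL(\varpi_i)\otimes\Pi_i(0)$. If $v=n$, then $\mathfrak B(M)=\mathbf 1\oplus M$.*
5. *For standard modules $X_1,X_2$, we have $[X_1\boxtimes X_2]=[\mathfrak B(M)\odot X_1\odot X_2]$ in the Grothendieck ring of $\mathcal D$.*

For $n=2$, part (3) is the main theorem of [CL], whose $\Pi_1(-t/2)$ is our $\Pi_1(0)$. For $v>n$, $\mathfrak B(M)$ is a quantum exterior algebra on the vector representation, which corresponds to the odd positive roots of $\mathfrak{sl}_{n|1}$. The right side of (3) is thus the rank-$n$ version of the "partially semisimplified quantum supergroup" of [CL]. We use that phrase only as a name for this Yetter–Drinfeld category.

For the second result, write $V^j=\Omega_j\otimes\pi^J_j$, where $\Omega_j$ is the space of vectors killed by all $J_m$ with $m>0$.

**Theorem B.** *Suppose $\kappa<0$. Let $r$ be a positive integer such that $r^2/\kappa$ and $rn$ are even integers. Then the extended parafermion vertex operator algebra $B=\bigoplus_{j\in\mathbb Z}\Omega_{rj}$ is $C_2$-cofinite.*

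For $n=2$ and $r=2v-u$ this is the conjecture of [ACR]. It is recorded in [CL] as proved in only a few cases.

### Method

The passage through $A$-modules and a relative Drinfeld centre follows [CLR, CL]. The proof in [CL] relies on explicit projective and induced modules. We replace this input by a filtration that measures the order of vanishing of one field.

Viewing $V\subset A$ as a localization is a known idea; see for example [BN]. We also use Mathieu's polynomial interpolation argument [Ma], Li's method for proving cofiniteness [Li2], and a variant of the Kazama–Suzuki transfer in [C2]. Rigidity rests on a recent preprint of McRae [McR], whose theorem is stated in Section 4.

## 2. The properties of $V$ that we use

Sections 3–6 hold in the following generality. Let $W$ be any strongly rational vertex operator algebra, let $\kappa\in\mathbb Q\setminus\{0,-2\}$, and let $n\ge2$. Give $A=W\otimes\Pi$ the conformal vector $\omega=\omega_W+\omega_{\rm Heis}-\frac n2\partial a$. Then $J$ is primary and $g=e^c$ has weight $n/2$. Let $V\subset A$ be a simple vertex subalgebra that contains $\omega,J,g$ and satisfies:

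* **(H1)** $A$ is generated by $V$ and $e^{-c}$.
* **(H2)** There is $f\in V^{-1}$ such that, for each $r\ge0$, the weights of $V^{-r}$ are at least $rn/2$, and its weight $rn/2$ subspace is spanned by $f^r=(f_{(-1)})^r\mathbf 1$.
* **(H3)** $V$ is isomorphic to its contragredient $V'$.

**The subregular algebra satisfies these hypotheses.** Here $\kappa>-1$, and $\kappa\ne0$ because $v\ge n$. Fehily's theorem on simple quotients [F] gives $V\subset W\otimes\Pi$ provided $i(t-1)\notin\mathbb Z_{\ge1}$ for $1\le i\le n-1$. This holds since $v\ge n$. Our $\omega$ is his $\tilde L$.

The algebra $V$ is strongly generated by $g=G^+$ and $f=G^-$, of charges $\pm1$ and weight $n/2$, together with $J$ and charge-zero fields of weights $2,\dots,n-1$. This gives (H2). It also gives $L_1V_1=0$, hence (H3).

For (H1), the subalgebra generated by $V$ and $e^{-c}$ contains $\Pi$. Fehily's formulas for the generators [F, Main Result 2] are triangular over $\Pi$ in the generators $W_2,\dots,W_n$ of $W$. So this subalgebra also contains $W$.

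**Weights.** For every $\lambda\in\mathbb C$, the charge $\lambda$ subspace of $L\otimes\Pi_p(\lambda)$ has lowest weight
$$\Delta_L-\tfrac12\kappa\,p(p+n)+\big(p+\tfrac n2\big)\lambda, \tag{1}$$
where $\Delta_L\in\mathbb Q$ is the lowest weight of $L$. The contragredient of $L\otimes\Pi_p(\lambda)$ is $L'\otimes\Pi_{-n-p}(-\lambda)$.

**The fields $g$ and $f$.** Write $Y(b,z)=b(z)=\sum_ib[i]z^i$. The operators $L_0-\frac n2J_0$ and $L_0+\frac n2J_0$ have eigenvalues in $\mathbb Z_{\ge0}$ on $V$. The first kills $g^r$ and the second kills $f^r$. These gradings and the commutator formula give (a) and (b) below.

* **(a)** The $g[i]$ commute with each other, and $Y(g^r,z)=g(z)^r$. The same holds for $f$.
* **(b)** For each $b\in V$ there is $d$ such that $(z-w)^d[g(z)^r,b(w)]=0$ for all $r\ge0$, and $(\operatorname{ad}g[i])^d\,b(w)=0$ for all $i$. The same holds for $f$.
* **(c)** $f^r_{(i)}g^r=0$ for $i\ge rn$, and $f^r_{(rn-1)}g^r$ is a nonzero multiple of $\mathbf 1$.

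The nonvanishing in (c) holds because the invariant form given by (H3) must pair $g^r\neq 0$ nontrivially with $f^r$, by (H2).

## 3. Localization and weight modules

For a weak $V$-module $N$, let $N_{\ge p}$ be the set of vectors on which every $g[i]$ with $i<p$ acts nilpotently. By (b) this is a submodule, and $N=\bigcup_pN_{\ge p}$. The class of modules with $N=N_{\ge p}$ is closed under subquotients and extensions.

Call $N$ *pure of order $p$* if $N=N_{\ge p}$ and $N_{\ge p+1}=0$. In that case $g[p]$ is injective on $N$. Each $\operatorname{gr}_pN=N_{\ge p}/N_{\ge p+1}$ is pure of order $p$.

**Lemma 3.1.** *Let $N\ne0$ be a weak module on which the $g[i]$ with $i<p$ and the $f[i]$ with $i<p'$ are locally nilpotent. Then $p+p'\le0$.*

*Proof.* The $f[i]$ with $i<p'$ commute, and almost all of them kill any given vector. So they have a common null vector $s\ne0$. Then $f(w)^rs=O(w^{rp'})$.

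On the subspace generated from $s$ by the $g[i]$, the series $\sum_{i<p}g[i]z^i$ is a nilpotent Laurent polynomial. Hence $g(z)^rs=O(z^{rp-C})$ with $C$ independent of $r$. By (c),
$$(w-z)^{rn}f(w)^rg(z)^rs=(w-z)^{rn}g(z)^rf(w)^rs .$$
This series therefore lies in $z^{rp-C}w^{rp'}N[[z,w]]$. Its value at $w=z$ is $Y(f^r_{(rn-1)}g^r,z)s$, a nonzero multiple of $s$. Thus $r(p+p')\le C$ for all $r$. ∎

**Lemma 3.2.** *Let $g(z)$ be a field with commuting coefficients on a vector space.*

1. *Suppose $x=g[p]$ is invertible and the $g[i]$ with $i<p$ are locally nilpotent. Write $g(z)=z^px(1+\epsilon(z))$. Then*
$$g(z)^r=z^{pr}x^r\sum_{m\ge0}\tbinom rm\epsilon(z)^m \tag{2}$$
*defines a field for every $r\in\mathbb Z$. If $g(z)^{-1}\partial g(z)=\sum c_mz^{-m-1}$, then $c_0=p$ and the $c_m$ with $m>0$ are locally nilpotent.*
2. *Suppose $g(z)h(z)=1$ for a field $h(z)$, and all coefficients of $g$ and $h$ commute. Then $c_0=\operatorname{Res}_zh\,\partial g$ is diagonalizable with integer eigenvalues, and the hypotheses of part 1 hold on its $p$-eigenspace.*

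*Proof.* On a cyclic subspace we may work in $\mathcal O((z))$, where $\mathcal O$ is a commutative $\mathbb C$-algebra.

In part 1, $\epsilon$ is a nilpotent element plus an element of $z\mathcal O[[z]]$. So $\epsilon^m\to0$, and $g^{-1}\partial g=p/z+\partial\log(1+\epsilon)$. The assertions follow.

In part 2, consider the order of $g$ modulo a prime of $\mathcal O$. The sets $\{\operatorname{ord}g\le p\}$ and $\{\operatorname{ord}g\ge p\}=\{\operatorname{ord}h\le-p\}$ are open in $\operatorname{Spec}\mathcal O$. So $\mathcal O$ is a finite product of rings on which the order is constant. Part 1 applies to each factor. ∎

In particular, a standard module of order $p$ is pure of order $p$.

**Lemma 3.3.** *Let $N$ be pure of order $p$, and put $x=g[p]$. The action of $V$ on $N$ extends to a weak $A$-module structure on $\widehat N=\mathbb C[x^{\pm1}]\otimes_{\mathbb C[x]}N$. Moreover, $A=\bigcup_{r\ge0}g[0]^{-r}V$.*

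*Proof.* *Step 1: the action of $V$.* For $s\in N$ and $r\in\mathbb Z$, set
$$b(z)\,x^rs=\sum_{i\ge0}\tbinom ri\,x^{r-i}\big((-\operatorname{ad}x)^ib(z)\big)s. \tag{3}$$
The sum is finite by (b), and (3) is a true identity for $r\ge0$. We must check compatibility with $x^r(xs)=x^{r+1}s$, and the Jacobi identity on $x^rs$. After multiplication by $x^{-r}$, each coefficient of each of these identities is polynomial in $r$. The identities hold for $r\ge0$, hence for all $r$.

*Step 2: locality of the inverse field.* Define $g(z)^r$ on $\widehat N$ by (2). Fix $b\in V$ and $s\in\widehat N$, and take $d$ as in (b). By (2) and (3), each coefficient of
$$z^{-pr}x^{-r}(z-w)^d\,[g(z)^r,b(w)]\,s$$
is polynomial in $r$. It vanishes for $r\ge0$, hence also for $r=-1$. So $h(z)=g(z)^{-1}$ is local with all fields of $V$.

*Step 3: the algebra generated is $A$.* On $A$ put $h(z)=e^{-c}(z)$. The fields of $V$ and the field $h(z)$ on $A\oplus\widehat N$ generate a vertex algebra $\tilde A$ that acts on both summands [Li1]. Restriction to $A$ gives a homomorphism $\tilde A\to A$. It is the identity on $V$, and it is onto by (H1).

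On $\tilde A$ itself, the fields of $g$ and $h$ commute and are mutually inverse. The operator $c_0$ on $\tilde A$ is the commutator with $c_0$ on $A\oplus\widehat N$. The latter is a scalar on each summand, so $c_0=0$ on $\tilde A$. By Lemma 3.2, $g[0]$ is invertible on $\tilde A$, and $h(z)$ is given there by (2) with $p=0$.

The subspace $\bigcup_rg[0]^{-r}V\subset\tilde A$ is stable under $V$ by (3), hence under $h(z)$ by (2). It contains the vacuum, so it equals $\tilde A$. Now let $y$ be in the kernel of $\tilde A\to A$. Some $g[0]^ry$ lies in $V$ and in the kernel, so it is zero. Hence $y=0$ and $\tilde A=A$. ∎

Call a weak module *$J$-integrable* if it is a direct sum of Fock modules for $J$. Weight modules are $J$-integrable. We use the standard fact that a module generated by vectors lying in Fock submodules is a direct sum of Fock modules.

For $\lambda\in\mathbb C/\mathbb Z$, let $\mathcal D_\lambda\subset\mathcal D$ consist of the modules with charges in $\lambda$. Call $\lambda$ *generic* if $\lambda\notin\mathbb Q/\mathbb Z$.

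**Proposition 3.4.**

1. *If $N$ is $J$-integrable and pure of order $p$, then $\widehat N$ is a direct sum of standard modules of order $p$.*
2. *$L_0$ is locally finite on every $J$-integrable weak $V$-module.*
3. *Standard modules and objects of $\mathcal D$ have finite length. The map $X\mapsto\operatorname{soc}X$ is a bijection from standard modules to simple weight modules. If $X$ has order $p$, then all composition factors of $X/\operatorname{soc}X$ have order greater than $p$.*
4. *For generic $\lambda$, the category $\mathcal D_\lambda$ is semisimple and its simple objects are the standard modules in it. The scalar $e^{4\pi iL_0}$ on such a module determines its order.*

*Proof.* (1) By Lemma 3.2, $c_0=p$ and the positive modes of $c$ are locally nilpotent. So each vector of $N$ lies in a sum of Fock modules for $\mathbb Cc\oplus\mathbb CJ$. Since $N$ generates $\widehat N$ over $A$, the whole module is such a sum. As for lattice algebras, it is then a direct sum of $\Pi$-modules $\Pi_p(\lambda)$. The multiplicity spaces are weak $W$-modules, and these are sums of simple ordinary modules [ABD].

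(2) We may assume that $N$ is finitely generated. By (b), there are $p,p'$ such that $N=N_{\ge p}$ and the $f[i]$ with $i<p'$ are locally nilpotent on $N$. Lemma 3.1 gives $N_{\ge1-p'}=0$, so the filtration is finite. By (1), $L_0$ is semisimple on each graded piece.

(3) Let $S$ be a simple weight module. Its filtration is finite, so $S$ is pure of some order $p$. By (1), some projection of $\widehat S$ onto a standard summand $X$ is injective on $S$. It is then injective on $\widehat S$, so $\widehat S=X$. We have $X/S=(X/S)_{\ge p+1}$, while $X$ is pure of order $p$. Hence every nonzero submodule of $X$ meets $S$, and $S=\operatorname{soc}X$. In particular, only finitely many simple weight modules have a given order and charge coset.

Now let $N$ be finitely generated or standard. In both cases there are $p,p'$ as in the proof of (2). Indeed, on a standard module of order $p$, the operator $L_0-(p+\frac n2)J_0$ is bounded below by (1) of Section 2, and $f[i]$ shifts it by $i+p+n$. So we may take $p'=-p-n$.

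By Lemma 3.1, the simple subquotients of $N$ have orders in $[p,-p']$. They therefore fall into finitely many isomorphism classes. Choose finitely many $(J_0,L_0)$-bidegrees such that each class is nonzero in one of them. The total dimension of $N$ in these bidegrees bounds its length. Finally, every standard module $X$ now has a simple submodule $S$, and $\widehat S=X$ by formula (2).

(4) By formula (1), $e^{4\pi iL_0}$ acts on $L\otimes\Pi_p(\lambda)$ as a root of unity times $e^{2\pi i(2p+n)\lambda}$. For fixed generic $\lambda$ this determines $p$. The operator $e^{4\pi iL_0}$ commutes with $V$. So all composition factors of an indecomposable $N\in\mathcal D_\lambda$ have the same order $p$. Applied to standard modules, this shows by part (3) that they are simple. Hence $g[p]$ is bijective on $N$, and part (1) applies to $N=\widehat N$. ∎

This proves Theorem A(1).

**Remark 3.5.** The whole section applies to $V^{(r)}=\bigoplus_jV^{rj}$, with data $rc$, $J/r$, $g^r$, $f^r$, $rn$, $\kappa/r^2$. (The condition $\kappa\neq-2$ has not been used.) Simplicity, (H2) and (H3) are inherited from $V$. For (H1), note that for each $w\in W$, Lemma 3.3 gives $w\otimes e^{jc}\in V$ for all large $j$.

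## 4. Cofiniteness and the tensor structure

We use the following device from [Li2]. Let $U$ be a vertex operator algebra of CFT type and $T$ a grading-restricted module, with full linear dual $T^*$. The vectors of $T^*$ on which all contragredient vertex operators are lower truncated form a weak $U$-module. If $y\in T^*$ annihilates $C_2(T)$, then the formula for the contragredient action gives
$$b(z)y=O(z^{-2d})\qquad(b\in U_d), \tag{4}$$
so $y$ belongs to this weak module. This applies in particular if $y$ annihilates $C_1(T)\supset C_2(T)$. If $y$ has nonzero components in infinitely many weights, then $\mathbb C[L_0]y$ is infinite-dimensional.

**Proof of Theorem B.** The vacuum space $B$ of $V^{(r)}$ is a vertex algebra, and there is a conformal embedding $V^{(r)}\subset B\otimes V_{\mathbb Z\beta}$ with $(\beta,\beta)=r^2/\kappa$ and $J\in\mathbb C\beta$ [Li3]. The lowest weight of $\Omega_j$ is $|j|n/2-j^2/2\kappa$. Since $\kappa<0$, the algebra $B$ is of CFT type.

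Let $T$ be any weak $B$-module. Then $T\otimes V_{\mathbb Z\beta}$ is a $J$-integrable weak $V^{(r)}$-module. By Proposition 3.4(2) and Remark 3.5, $L_0$ is locally finite on it, hence on $T$.

If $B/C_2(B)$ were infinite-dimensional, some $y\in B^*$ annihilating $C_2(B)$ would have infinitely many nonzero homogeneous components. It would lie in a weak $B$-module on which $L_0$ is not locally finite. This is a contradiction. ∎

Now let $R=V_{\mathbb Z\alpha}$ with $(\alpha,\alpha)=2$. Put $K=J-\alpha\in V\otimes R$ and
$$U=\ker K_0=\bigoplus_{i\in\mathbb Z}V^{2i}\otimes\pi_{i\alpha}.$$
This is a simple, self-contragredient, $\mathbb Z$-graded vertex operator algebra of CFT type. We need two standard facts about weak $U$-modules $T$ that are sums of Fock modules for $\mathbb CJ\oplus\mathbb C\alpha$ and on which $K_0$ is a scalar $\lambda$.

* Since $(K,K)=\kappa+2\ne0$, the Heisenberg algebra of $K$ is a tensor factor of $U$. Replacing the corresponding Fock factor of $T$ shifts $\alpha_0$ by any desired constant. It affects neither length nor $C_1$-cofiniteness.
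* If $\alpha_0$ has eigenvalues in $2\mathbb Z$, then
$$T=\bigoplus_iN^{\lambda+2i}\otimes\pi_{i\alpha}\subset N\otimes R \tag{5}$$
for a $J$-integrable weak $V^{(2)}$-module $N$. The correspondence $T\leftrightarrow N$ is an equivalence. This is the $Z$-algebra construction [Li3]: $N$ is the vacuum space for $\alpha$, and its action is defined by $Y_T(b\otimes e^{i\alpha},z)=Y_N(b,z)\otimes Y_R(e^{i\alpha},z)$ for $b\in V^{2i}$.

**Proposition 4.1.** *A grading-restricted generalized $U$-module is $C_1$-cofinite if and only if it has finite length.*

*Proof.* A $C_1$-cofinite module is finitely generated. The nilpotent parts of $J_0$ and $\alpha_0$ are nilpotent module endomorphisms. Filtering by powers of the ideal they generate, we reduce to finitely generated modules on which $J_0$ and $\alpha_0$ are semisimple. After passing to summands and shifting $\alpha_0$, such a module has the form (5) with $N$ a finitely generated weight module. It has finite length by Proposition 3.4(3).

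For the converse, $C_1$-cofiniteness is preserved by extensions, so let $T$ be simple. We may assume that $T'$ has the form (5), with $N$ simple. Let $T^\circ\subset T'$ be the annihilator of $C_1(T)$. It is graded by charge and weight, and it is killed by $J_m$ and $\alpha_m$ for $m>0$. We show that it is finite-dimensional.

*Only finitely many charges occur.* A nonzero vector of $T^\circ$ of fixed charge has the form $s\otimes e^{i\alpha}$. Apply (4) to $g^2\otimes e^\alpha$ and $f^2\otimes e^{-\alpha}$, which have weight $n+1$. This gives
$$g^2(z)s=O(z^{-2n-2-2i}),\qquad f^2(z)s=O(z^{-2n-2+2i}).$$
Since $s$ generates $N$, the coefficients below these orders are locally nilpotent on $N$, by (b). If both $i$ and $i'$ occur, Lemma 3.1 for $V^{(2)}$ gives $i'-i\le2n+2$.

*Each charge contributes a finite-dimensional space.* Otherwise, let $y\in T^*$ be an infinite sum of nonzero vectors of $T^\circ$ of one charge and distinct weights. By (4), $y$ generates a weak $U$-module. Since $y$ is a Heisenberg highest-weight vector, this module has the form (5). By Proposition 3.4(2), $L_0$ is locally finite on it. This contradicts the choice of $y$. ∎

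We now use two general results.

* **Rigidity [McR].** Let $U$ be a simple, self-contragredient, $\mathbb Z$-graded vertex operator algebra. Suppose the category $\mathcal C^1_U$ of $C_1$-cofinite grading-restricted generalized modules is closed under contragredients. Then $\mathcal C_U^1$ is a locally finite abelian braided ribbon category, with duals given by contragredients.
* **Extensions [HKL, CKM, CMY1].** A conformal extension lying in a vertex tensor category is a commutative algebra in it. Its modules in that category are the local modules of this algebra, and they carry the vertex algebraic braided tensor structure. If $\mathcal C_U^1$ is closed under contragredients, this also holds in its direct limit completion.

For odd $n$, the algebras $V$ and $A$ are $\frac12\mathbb Z$-graded. When applying extension theory one may use $\omega+\frac12\partial J$ instead. This makes them $\mathbb Z$-graded and changes neither the modules nor the intertwining operators.

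In any rigid braided category, let $\vartheta_Z=\mathsf d_Z^{-1}\mathsf d_Z^{\rm rev}$. Here $\mathsf d_Z,\mathsf d^{\rm rev}_Z:Z\to Z^{**}$ are the Drinfeld isomorphisms of the braiding and of its reverse. Then $\vartheta$ is a natural automorphism preserved by braided tensor functors. In a ribbon category it is the square of the twist.

**Proposition 4.2.** *$\mathcal D$ is a rigid braided tensor category under $\boxtimes$. Its duals are contragredients, and $\vartheta=e^{4\pi iL_0}$ on simple objects.*

*Proof.* By Proposition 4.1, $\mathcal C_U^1$ is closed under contragredients, so it is ribbon. For simple $N\in\mathcal D$, the $K_0$-eigenspaces of $N\otimes R$ are simple $U$-modules. They are grading-restricted, because the bound (1) is linear in the charge while $e^{i\alpha}$ has weight $i^2$. So $N\otimes R$ lies in the direct limit completion of $\mathcal C_U^1$ for every $N\in\mathcal D$.

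The $K_0$-eigenspaces of the simple algebra $V\otimes R$ are simple currents [CKLR]. Hence a module with semisimple $K_0$, whose eigenvalues lie in one coset of $\mathbb Z$, is induced from any one of its eigenspaces.

Let $\mathcal E\subset\mathcal C_U^1$ consist of the modules that have trivial monodromy with these simple currents, on which $J_0$ and $\alpha_0$ are semisimple, and whose $\alpha_0$-eigenvalues lie in $2\mathbb Z$. This subcategory is closed under tensor products and duals. The modules induced from $\mathcal E$ are exactly the $N\otimes R$ with $N\in\mathcal D$. Induction from $\mathcal E$ is a braided tensor functor. So these modules form a rigid braided tensor category, with the stated $\vartheta$.

Intertwining operators among the modules $N\otimes R$ are exactly the $\mathcal Y\otimes Y_R$, where $\mathcal Y$ is an intertwining operator for $V$. So the resulting tensor product, associativity and braiding on $\mathcal D$ are the vertex algebraic ones. Finally, the symmetry of intertwining operators gives $\operatorname{Hom}(N_1\boxtimes N,V')\cong\operatorname{Hom}(N_1,N')$. With (H3), this identifies $N^*$ with $N'$. ∎

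This proves Theorem A(2). In particular, $\boxtimes$ is exact.

## 5. $A$-modules are modules over a Hopf algebra

By Proposition 3.4(3), $A$ is a commutative algebra in $\mathcal D$. Put $Q=A/V$. We have $A=A_{\ge0}$, and $Q=Q_{\ge1}$ by Lemma 3.3.

**Lemma 5.1.** *If $N\in\mathcal D$ and $N=N_{\ge p}$, then $A\boxtimes N=(A\boxtimes N)_{\ge p}$ and $Q\boxtimes N=(Q\boxtimes N)_{\ge p+1}$.*

*Proof.* By exactness it suffices to treat $S_1\boxtimes S_2$, where $S_1$ is simple of order $p_1\ge0$ and $S_2$ is simple of order $p$. Choose nonzero $s_i\in S_i$ with $g(z)s_1=O(z^{p_1})$ and $g(z)s_2=O(z^p)$. Let $\mathcal Y$ be the universal intertwining operator. Since $s_i$ generates $S_i$, the coefficients of $y(w)=\mathcal Y(s_1,w)s_2$ generate $S_1\boxtimes S_2$.

As $p_1\ge0$, the field $g(z)$ commutes with $\mathcal Y(s_1,w)$. So $g[i]y(w)=0$ for $i<p$, which proves the first assertion.

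If $p_1\ge1$, then $0=\mathcal Y(g_{(-1)}s_1,w)s_2=g(w)y(w)$. Therefore
$$g[p]^r\,y(w)=\Big(-\sum_{i\ge1}g[p+i]w^i\Big)^ry(w).$$
Since $y(w)$ is lower truncated, each of its coefficients is killed by a power of $g[p]$. This proves the second assertion. ∎

Write $\tau$ for the braiding. Let $(\mathcal B,\odot)$ be the monoidal category of $A$-modules $(E,\mu_E)$ in $\mathcal D$, where the right action is $\mu_E\tau_{E,A}$. Induction $I(N)=A\boxtimes N$ is exact, monoidal, and left adjoint to restriction. When we apply $I$ to an $A$-module, we first restrict it to $V$.

By Lemma 3.2(2) and Proposition 3.4(1), the subcategory of local modules is $\mathcal C$. For $E\in\mathcal B$ and $X\in\mathcal C$, the braiding descends to a natural isomorphism $\tau_{E,X}:E\odot X\to X\odot E$.

**Lemma 5.2.** *Every simple object of $\mathcal B$ lies in $\mathcal C$, and $\odot$ is exact. The functor $\operatorname{gr}=\bigoplus_p\operatorname{gr}_p$ is an exact faithful monoidal functor $\mathcal B\to\mathcal C$. It is the identity on $\mathcal C$, and $\operatorname{gr}\tau_{E,X}=\tau_{\operatorname{gr}E,X}$.*

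*Proof.* By Lemma 5.1, each $E_{\ge p}$ is an $A$-submodule. Put $F=\operatorname{gr}_pE$. The map $\mu_F(\tau_{F,A}\tau_{A,F}-1):A\boxtimes F\to F$ vanishes on $V\boxtimes F$, so it factors through $Q\boxtimes F$. By Lemma 5.1 its image lies in $F_{\ge p+1}=0$. Thus $F$ is local, and it is a sum of standard modules of order $p$.

It follows that the length of $E_{\ge p}$ in $\mathcal B$ is the number of composition factors of $E$ of order at least $p$. This number is additive, so the left exact functor $E\mapsto E_{\ge p}$ is exact. Hence $\operatorname{gr}$ is exact and faithful.

Define $\operatorname{Tor}^A_i(E,F)$ by the bar complex. It has long exact sequences because $\boxtimes$ is exact. It vanishes for $i>0$ when $E\in\mathcal C$, since such an $E$ is rigid and so $E\odot-$ is exact. By induction on length it vanishes for all $E$. Hence $\odot$ is exact.

Consequently, the product filtration on $E\odot F$ has $p$-th graded piece $\bigoplus_{i+j=p}\operatorname{gr}_iE\odot\operatorname{gr}_jF$, which has order $p$. So the product filtration is the order filtration, and $\operatorname{gr}$ is monoidal. The last assertion follows from naturality of $\tau$. ∎

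Fix a generic $\lambda_0$, and let $X_0=W\otimes\Pi_0(\lambda_0)$, an invertible object of $\mathcal C$. By Proposition 3.4(4), a generic standard module $X$ is simple and projective in $\mathcal D$. By adjunction, $I(X)$ is the projective cover of $X$ in $\mathcal B$. Thus $P=I(X_0)\odot X_0^{-1}$ is the projective cover of the unit object $\mathbf 1$, and
$$I(X)\cong P\odot X\qquad\text{for generic standard }X. \tag{6}$$
Put $H=\operatorname{gr}P$ and $H_p=\operatorname{gr}_pP$. The lowest graded piece of $P$ is a semisimple quotient of $P$. Hence $H_p=0$ for $p<0$, and $H_0=\mathbf 1$. Let $\eta:\mathbf 1\to H$ be the inclusion.

**Proposition 5.3.** *$H$ is a connected graded Hopf algebra in $\mathcal C$, and $\operatorname{gr}$ lifts to a monoidal equivalence from $\mathcal B$ to the category of $H$-modules in $\mathcal C$. Objects of $\mathcal C$ go to trivial modules.*

*Proof.* For $X\in\mathcal C$, consider the map
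$$\operatorname{Hom}_{\mathcal B}(P\odot X,E)\to\operatorname{Hom}_{\mathcal C}(X,\operatorname{gr}E),\qquad\phi\mapsto\operatorname{gr}(\phi)\circ(\eta\odot1). \tag{7}$$
Both sides are exact in $E$, and the map is bijective for simple $E$. So it is always bijective.

Let $e_E:P\odot\operatorname{gr}E\to E$ correspond to the identity. Then $e_{E\odot X}=e_E\odot1$. Hence the monad of the adjunction (7) is given by the algebra $(H,\operatorname{gr}e_P,\eta)$. Since $\operatorname{gr}$ is exact and faithful, Beck's theorem identifies $\mathcal B$ with $H$-modules. The action on $\operatorname{gr}E$ is $\operatorname{gr}e_E$.

Let $\delta:P\to P\odot P$ correspond to $\eta\odot\eta$. Then
$$e_{E\odot F}=(e_E\odot e_F)\,(1\odot\tau_{P,\operatorname{gr}E}\odot1)\,(\delta\odot1\odot1),$$
because both sides correspond to the identity under (7). Applying $\operatorname{gr}$ shows that $H$ acts on products through $\operatorname{gr}\delta$ and the braiding of $\mathcal C$.

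The module axiom for $P\odot P$ now says that $\operatorname{gr}\delta$ is an algebra map. Coassociativity and the counit axiom for $H\to H_0$ follow from (7). So $H$ is a bialgebra and the equivalence is monoidal. A connected graded bialgebra has an invertible antipode. ∎

**Proposition 5.4.** *Put $\Lambda=W\otimes\Pi_n(0)$.*

1. *$H_n\cong\Lambda$, and $H_p=0$ for $p>n$.*
2. *$\operatorname{gr}I(Q)\cong\bigoplus_{p>0}H_p$.*
3. *$[X_1\boxtimes X_2]=[H\odot X_1\odot X_2]$ for all standard $X_1,X_2$.*

*Proof.* (1) The dual of $X_0$ in $\mathcal D$ is $X_0'=X_0^{-1}\odot\Lambda^{-1}$. The monoidal functor $\operatorname{gr}\circ I$ preserves duals. By (6) we get $(H\odot X_0)^*\cong H\odot X_0'$, that is, $H\cong H^*\odot\Lambda$. Compare the components of order at least $n$.

(2), (3) Restriction from the Grothendieck group of $\mathcal B$ to that of $\mathcal D$ is injective, by the triangularity in Proposition 3.4(3). For $X\in\mathcal C$, both $I(X)$ and $I(A)\odot X$ restrict to $A\boxtimes X$. Hence $[I(X)]=[I(A)][X]$. Taking $X=X_0$ gives $[I(A)]=[H]$. Part (2) now follows from the exact sequence $0\to\mathbf 1\to I(A)\to I(Q)\to0$. Part (3) follows because $I(X_1)\odot X_2$ restricts to $X_1\boxtimes X_2$. ∎

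## 6. The braided equivalence

Let $\mathcal Z$ be the full subcategory of the Drinfeld centre of $\mathcal B$ consisting of the objects $(Z,\sigma)$ with $\sigma_{Z,X}=\tau_{Z,X}$ for all $X\in\mathcal C$. For the module category of a braided Hopf algebra, this relative centre is the rigid braided category of Yetter–Drinfeld modules ([Be]; see also [CLR]). So Lemma 5.2 and Proposition 5.3 give
$$\mathcal Z\simeq{}^H_H\mathcal{YD}(\mathcal C).$$
The braidings $\tau_{N,E}$ give $I(N)$ a half-braiding. This lifts $I$ to an exact braided tensor functor $\Phi:\mathcal D\to\mathcal Z$, the Schauenburg functor of [CLR]. The grading by charge cosets gives $\mathcal Z=\bigoplus_\lambda\mathcal Z_\lambda$, and $\Phi$ respects it.

**Lemma 6.1.** *Let $X$ be a generic standard module of order $p$, and let $Z\in\mathcal Z$ satisfy $Z=Z_{\ge p}$. Then $\operatorname{Hom}_{\mathcal Z}(\Phi X,Z)=\operatorname{Hom}_{\mathcal C}(X,\operatorname{gr}_pZ)$.*

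*Proof.* By (6) and (7), it suffices to show that every $\mathcal B$-morphism $\phi:\Phi X\to Z$ respects the half-braidings. Put
$$D_E=\sigma_{Z,E}(\phi\odot1)-(1\odot\phi)\sigma_{\Phi X,E}:\ P\odot X\odot E\to E\odot Z .$$
This is natural in $E$ and vanishes for $E\in\mathcal C$.

Suppose the orders occurring in $E$ lie in $[i,j]$ with $i<j$, and use induction on $j-i$. Then $D$ vanishes for $E_{\ge i+1}$ and for $E/E_{\ge j}$. So $D_E$ factors through a map
$$P\odot X\odot\operatorname{gr}_iE\to\operatorname{gr}_jE\odot Z .$$
By (7), this corresponds to a map in $\mathcal C$ from an object of order $p+i$ to an object whose orders are at least $p+j$. It is therefore zero. ∎

**Theorem 6.2.** *$\Phi$ is an equivalence. Hence $\mathcal D\simeq{}^H_H\mathcal{YD}(\mathcal C)$ as braided tensor categories.*

*Proof.* *Generic cosets.* Let $\lambda$ be generic. Let $Z\in\mathcal Z_\lambda$ be simple, and let $p$ be the lowest order occurring in $\operatorname{gr}Z$. By Lemma 6.1, $Z$ is a quotient of $\Phi X$ for some standard $X$ of order $p$. So the scalar $\vartheta_Z$ equals $\vartheta_X$. By Propositions 4.2 and 3.4(4), this scalar determines $p$.

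Now let $X\in\mathcal D_\lambda$ be any standard module, of order $p$. All composition factors of $\Phi X$ in $\mathcal Z$ have the same $\vartheta$, hence lowest order $p$. Since $\operatorname{gr}_p\Phi X=X$ is simple, there is only one composition factor. So the $\Phi X$ are simple, pairwise non-isomorphic, and exhaust the simple objects of $\mathcal Z_\lambda$.

An extension between two of them splits. If their orders differ, it is split by $\vartheta$. If their orders agree, it splits by Lemma 6.1, since $\operatorname{gr}_p$ is exact and $\mathcal C$ is semisimple. Thus $\Phi:\mathcal D_\lambda\to\mathcal Z_\lambda$ is an equivalence.

*Rational cosets.* Let $\lambda\in\mathbb Q/\mathbb Z$, so that $\lambda-\lambda_0$ is generic. For $N_1\in\mathcal D_{\lambda-\lambda_0}$ and $N\in\mathcal D_\lambda$, rigidity gives
$$\operatorname{Hom}(N_1\boxtimes X_0,N)=\operatorname{Hom}(N_1,N\boxtimes X_0').$$
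By the generic case, $\Phi$ is bijective on this space.

The evaluation $X_0'\boxtimes X_0\to V$ is onto. So every $N\in\mathcal D_\lambda$ has a presentation
$$N_2\boxtimes X_0\to N_1\boxtimes X_0\to N\to0,\qquad N_1,N_2\in\mathcal D_{\lambda-\lambda_0}.$$
By left exactness of $\operatorname{Hom}$, the functor $\Phi$ is fully faithful.

In the same way, every $Z\in\mathcal Z_\lambda$ is the cokernel of a map $Z_2\odot\Phi X_0\to Z_1\odot\Phi X_0$ with $Z_1,Z_2\in\mathcal Z_{\lambda-\lambda_0}$. Both terms lie in the essential image of $\Phi$. Since $\Phi$ is full and exact, so does $Z$. ∎

## 7. Identification of the Hopf algebra

We return to the subregular algebra and show that $H\cong\mathfrak B(M)$. We use the following known facts about $W$ ([Ar], [AvE], [C1, §6]). Write $\zeta^x=e^{\pi itx}$ and $[m]=(\zeta^m-\zeta^{-m})/(\zeta-\zeta^{-1})$.

* **(W1)** The lowest weights are
$$\Delta_{L(\mu)}=\tfrac t2(\mu,\mu+2\rho)-(\mu,\rho),\qquad\Delta_{L(\nu,0)}=\tfrac1{2t}(\nu,\nu+2\rho)-(\nu,\rho).$$
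* **(W2)** The $L(\mu)$ obey the fusion rules of $\mathfrak{sl}_n$ at level $v-n$.
* **(W3)** The categorical dimensions, read from the $S$-matrix, are
$$\dim L(\mu)=(-1)^{2(\mu,\rho)}\prod_{\gamma>0}\frac{[(\mu+\rho,\gamma)]}{[(\rho,\gamma)]},$$
where $\gamma$ runs over the positive roots.
* **(W4)** The only isomorphisms among the $L(\nu,\mu)$ come from rotating both sets of affine Dynkin labels simultaneously.

By (W4), distinct weights $\mu$ in one class modulo the root lattice give non-isomorphic modules $L(\mu)$. Indeed, a nontrivial rotation fixes $\nu=0$ only if $u=n$. In that case $v$ is prime to $n$, so the rotation changes the class of $\mu$.

### The case $v=n$

Let $p>0$ be minimal with $H_p\ne0$, so that $p\le n$. By Proposition 5.4(2), $H_p$ is a quotient of $I(Q)$. By adjunction there is a nonzero $V$-map $Q\to L\otimes\Pi_p(0)$ for some $L=L(\nu,0)$. Comparing weights by (1) gives
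$$\Delta_L-\tfrac12\kappa\,p(p+n)\in\mathbb Z .$$
Here $2u\Delta_L\in\mathbb Z$ by (W1), and $\kappa=(n-1)u/n^2-1$. Since $n$ is prime to $(n-1)u$, it follows that $n^2$ divides $p(p+n)$. So the rational number $x=p/n$ satisfies $x^2+x\in\mathbb Z$, and it is therefore an integer. Hence $p=n$.

Thus $H=\mathbf 1\oplus\Lambda$ with $\Lambda=M$. This Hopf algebra is generated by $M$, which is its object of primitives. So $H=\mathfrak B(M)$.

### The case $v>n$

**Lemma 7.1.** *$M$ is a summand of $H_1$.*

*Proof.* Let $m\in M$ be the tensor product of the highest-weight vector of $L(\varpi_1)$ with $e^a$. Consider the screening operator
$$S:A\to M,\qquad S(b)=\operatorname{Res}_z e^{zL_{-1}}\,b(-z)\,m .$$
In the Miura realization, $\int e^{a-\varpi_1}(z)\,dz$ annihilates the universal subregular algebra [F, Main Results 1 and 2]. This is stated there for generic $k$. On the explicit generators it is an identity rational in $k$, so it holds at every noncritical level. The vector $e^{-\varpi_1}$ generates a highest-weight module with simple quotient $L(\varpi_1)$; this fixes our labelling relative to the diagram automorphism. Passing to simple quotients gives $S(V)=0$.

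Since $S$ is a derivation, it is $V$-linear and factors through $Q$. Since $(a,c)=1$, the series $e^{-c}(z)m$ has a simple pole, so $S(e^{-c})\ne0$. Hence $\operatorname{Hom}_{\mathcal B}(I(Q),M)\ne0$. Now apply Proposition 5.4(2). ∎

**Lemma 7.2.** *For $0\le m\le n$, we have $\mathfrak B(M)_m\cong L(\varpi_m)\otimes\Pi_m(0)$.*

*Proof.* We first compute the braiding. Put $L=L(\varpi_1)$. Its square is $L(2\varpi_1)\oplus L(\varpi_2)$, where the first summand is absent if $v=n+1$. By (W1) and the balancing axiom, $\tau_{L,L}$ acts on these summands by $\varepsilon_1\zeta^{(n-1)/n}$ and $\varepsilon_2\zeta^{-(n+1)/n}$, for some signs $\varepsilon_1,\varepsilon_2$.

In a ribbon category with twist $\theta$, we have $\operatorname{tr}\tau_{L,L}=\theta_L\dim L$. By (W3) this reads
$$\varepsilon_1\zeta\,[n+1]+\varepsilon_2\zeta^{-1}[n-1]=\zeta^n[2].$$
The equation holds identically for $(\varepsilon_1,\varepsilon_2)=(1,-1)$. The choices $(1,1)$ and $(-1,1)$ would force $[n-1]=0$ and $[2]=0$ respectively. Both are impossible since $v>n$. So $\varepsilon_2=-1$. Then $\varepsilon_1=1$ unless $[n+1]=0$, which is the case where the first summand is absent.

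The self-braiding of $\Pi_1(0)$ is $e^{\pi i(a,a)}=e^{-\pi i\kappa}=-\zeta^{-(n-1)/n}$. So $\tau_{M,M}$ acts by $-1$ on the $2\varpi_1$ summand and by $q=e^{-2\pi it}$ on the $\varpi_2$ summand. Here $q$ is a primitive $v$-th root of unity.

The braid generators $T_i$ on $M^{\odot m}$ therefore satisfy $(T_i+1)(T_i-q)=0$. By definition, $\mathfrak B(M)_m$ is the image of $\Sigma=\sum_{w\in S_m}T_w$. Let $E_m$ be the joint $q$-eigenobject of the $T_i$. We have $T_i\Sigma=q\Sigma$, and $\Sigma$ acts on $E_m$ by $\prod_{j\le m}\frac{1-q^j}{1-q}$. This scalar is nonzero for $m\le n<v$. So $\mathfrak B(M)_m\cong E_m$.

By (W2), the simple summands of $M^{\odot m}$ are labelled by partitions of $m$ according to the Pieri rule. Different partitions give non-isomorphic objects, by the remark after (W4). The column $(1^m)$ occurs once. It does not occur in the $(-1)$-eigenobject of any $T_i$, because that eigenobject contains only partitions with at least two columns. So $E_m$ contains $L(\varpi_m)\otimes\Pi_m(0)$.

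By induction and the inclusion $E_m\subset E_{m-1}\odot M$, the only other possible summand of $E_m$ is $(2,1^{m-2})$. The full twist of the braid group is a scalar on $E_m$. By balancing, the lowest weights of all $W$-modules occurring in $E_m$ therefore agree modulo $\mathbb Z$. By (W1), those of $(2,1^{m-2})$ and $(1^m)$ differ by $mt$ modulo $\mathbb Z$, and $mt\notin\mathbb Z$. So $(2,1^{m-2})$ does not occur. ∎

**Proposition 7.3.** *$H\cong\mathfrak B(M)$ as Hopf algebras.*

*Proof.* The subobject $M\subset H_1$ is primitive for degree reasons. Let $H'\subset H$ be the Hopf subalgebra it generates. By the minimality property of Nichols algebras, there is a graded Hopf surjection $\psi:H'\to\mathfrak B(M)$. Now $\mathfrak B(M)_n\ne0$ by Lemma 7.2, and $H_n$ is simple by Proposition 5.4(1). So $H'_n=H_n$, and $\psi$ is injective on $H_n$.

For a Hopf algebra in a rigid braided abelian category, the object of left integrals is invertible [BKLT]. Here this means that the largest subobject of $H$ killed by left multiplication by $H_{>0}$ is simple. It contains $H_n$, so it equals $H_n$. The top component of a nonzero ideal is killed by $H_{>0}$. Hence every nonzero ideal of $H$ contains $H_n$. In the same way, every nonzero ideal of $H^*$ contains $H_n^*$.

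The annihilator of the subcoalgebra $H'$ is an ideal of $H^*$ that does not contain $H_n^*$. So it is zero, and $H'=H$. Then $\ker\psi$ is an ideal of $H$ that does not contain $H_n$. So it is zero too. ∎

**Proof of Theorem A.** Parts (1) and (2) are Propositions 3.4(3) and 4.2. We have shown that $H\cong\mathfrak B(M)$ for all $v\ge n$. Part (3) is then Theorem 6.2. Part (4) follows from Lemma 7.2, Proposition 5.4(1) and the case $v=n$ above. Part (5) is Proposition 5.4(3). ∎

## References

[ABD] T. Abe, G. Buhl, C. Dong, *Rationality, regularity, and $C_2$-cofiniteness*, Trans. Amer. Math. Soc. 356 (2004).

[ACK] T. Arakawa, T. Creutzig, K. Kawasetsu, *Weight representations of affine Kac–Moody algebras and small quantum groups*, arXiv:2311.10233.

[ACKR] J. Auger, T. Creutzig, S. Kanade, M. Rupert, *Braided tensor categories related to $\mathcal B_p$ vertex algebras*, Comm. Math. Phys. 378 (2020).

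[ACR] J. Auger, T. Creutzig, D. Ridout, *Modularity of logarithmic parafermion vertex algebras*, arXiv:1704.05168.

[Ad] D. Adamović, *Realizations of simple affine vertex algebras and their modules: the cases $\widehat{sl(2)}$ and $\widehat{osp(1,2)}$*, Comm. Math. Phys. 366 (2019).

[AKR] D. Adamović, K. Kawasetsu, D. Ridout, *A realisation of the Bershadsky–Polyakov algebras and their relaxed modules*, Lett. Math. Phys. 111 (2021).

[Ar] T. Arakawa, *Rationality of W-algebras: principal nilpotent cases*, Ann. of Math. 182 (2015).

[AvE] T. Arakawa, J. van Ekeren, *Modularity of relatively rational vertex algebras and fusion rules of principal affine W-algebras*, arXiv:1612.09100.

[Be] Yu. Bespalov, *Crossed modules and quantum groups in braided categories*, Appl. Categ. Structures 5 (1997).

[BKLT] Yu. Bespalov, T. Kerler, V. Lyubashenko, V. Turaev, *Integrals for braided Hopf algebras*, J. Pure Appl. Algebra 148 (2000).

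[BN] D. Butson, S. Nair, *Inverse Hamiltonian reduction for affine W-algebras in type A*, arXiv:2508.18248.

[C1] T. Creutzig, *Fusion categories for affine vertex algebras at admissible levels*, arXiv:1807.00415.

[C2] T. Creutzig, *Tensor categories of weight modules of $\widehat{\mathfrak{sl}}_2$ at admissible level*, J. London Math. Soc. 110 (2024).

[CKLR] T. Creutzig, S. Kanade, A. Linshaw, D. Ridout, *Schur–Weyl duality for Heisenberg cosets*, arXiv:1611.00305.

[CKM] T. Creutzig, S. Kanade, R. McRae, *Tensor categories for vertex operator superalgebra extensions*, arXiv:1705.05017.

[CL] T. Creutzig, S. Lentner, *Affine $\mathfrak{sl}_2$ at admissible levels and quantum $\mathfrak{sl}_{2|1}$*, arXiv:2609.12895.

[CLR] T. Creutzig, S. Lentner, M. Rupert, *An algebraic theory for logarithmic Kazhdan–Lusztig correspondences*, arXiv:2306.11492.

[CMY1] T. Creutzig, R. McRae, J. Yang, *Direct limit completions of vertex tensor categories*, arXiv:2006.09711.

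[CMY2] T. Creutzig, R. McRae, J. Yang, *Ribbon categories of weight modules for affine $\mathfrak{sl}_2$ at admissible levels*, arXiv:2411.11386.

[F] Z. Fehily, *Subregular W-algebras of type A*, arXiv:2111.05536.

[FKR] Z. Fehily, K. Kawasetsu, D. Ridout, *Classifying relaxed highest-weight modules for admissible-level Bershadsky–Polyakov algebras*, arXiv:2007.03917.

[FR] Z. Fehily, D. Ridout, *Modularity of Bershadsky–Polyakov minimal models*, arXiv:2110.10336.

[HKL] Y.-Z. Huang, A. Kirillov Jr., J. Lepowsky, *Braided tensor categories and extensions of vertex operator algebras*, Comm. Math. Phys. 337 (2015).

[Li1] H. Li, *Local systems of vertex operators, vertex superalgebras and modules*, J. Pure Appl. Algebra 109 (1996).

[Li2] H. Li, *Some finiteness properties of regular vertex operator algebras*, J. Algebra 212 (1999).

[Li3] H. Li, *On abelian coset generalized vertex algebras*, Commun. Contemp. Math. 3 (2001).

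[Ma] O. Mathieu, *Classification of irreducible weight modules*, Ann. Inst. Fourier 50 (2000).

[McR] R. McRae, *Rigidity for pivotal braided r-categories of moderate growth and applications to vertex operator algebras*, arXiv:2611.17732.

[NORW] H. Nakano, F. Orosz Hunziker, A. Ros Camacho, S. Wood, *Fusion rules and rigidity for weight modules over the simple admissible affine $\mathfrak{sl}(2)$ and $\mathcal N=2$ superconformal vertex operator superalgebras*, arXiv:2411.11387.
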